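\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\g{\gamma}
\def\G{\Gamma}
\def\e{\epsilon}
\def\o{\omega}
\def\s{\sigma}
\def\k{\kappa}
\def\l{\lambda}
\def\vp{\varphi}
\def\i{^{-1}}
\def\<{\langle}
\def\>{\rangle}
\def\bG{\mathbf G}
\def\bB{\mathbf B}
\def\bT{\mathbf T}
\def\bU{\mathbf U}
\def\bM{\mathbf M}
\def\bN{\mathbf N}
\def\bH{\mathbf H}
\def\bJ{\mathbf J}
\def\BF{\mathbb F}
\def\BG{\mathbb G}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BZ{\mathbb Z}
\def\CD{\mathcal D}
\def\CK{\mathcal K}
\def\CO{\mathcal O}
\def\CU{\mathcal U}
\def\CV{\mathcal V}
\def\CX{\mathcal X}
\def\fh{\mathfrak h}
\def\ft{\mathfrak t}
\def\sF{\mathsf F}
\def\sV{\mathsf V}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}
\def\Ad{\mathrm{Ad}}
\def\Gal{\mathrm{Gal}}
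\def\val{\mathrm{val}}
\def\der{\mathrm{der}}
\def\Spec{\mathrm{Spec}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Local monodromy of Newton strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the local $p$-adic monodromy of Newton strata on the loop Steinberg cross-section of an unramified reductive group. As an application we treat the universal deformation of any bi-infinitesimal $p$-divisible group, with or without a principal polarization, and any component of a stratum whose polygon stays away from the special one. The monodromy is maximal on each slope, whatever its multiplicity. On all slopes together it is open, but contrary to expectation it need not be maximal: it has an explicit cyclic defect of order prime to $p$, which is attained when the $a$-number is one.
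\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Igusa's theorem}
Let $X_0$ be a $p$-divisible group over an algebraically closed field $\BF$ of characteristic $p$. Its universal deformation space in characteristic $p$ is stratified by Newton polygons. Let $Z$ be an irreducible component of a stratum. The Galois group of the function field of $Z$ acts on the quasi-isogenies from a constant group to the geometric generic fibre. The image $\G_Z$ is the \emph{local monodromy group}, and the problem is to compute it. Igusa \cite{I} did so for a supersingular elliptic curve. Later work covers the following cases:

(1) one-dimensional formal groups, by Gross \cite{G}, Chai \cite{C1} and Strauch \cite{Str};

(2) the \'etale part on the $p$-rank strata, by Tian \cite{T} and Lau \cite{L};

(3) a new slope of multiplicity one, not of the form $(s-1)/s$, for which Achter and Norman \cite{AN} construct a deformation with open monodromy.

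The general expectation, recorded in \cite[\S 1]{L}, is that the monodromy of a universal family is as large as possible. For unit-root local systems near points of Shimura varieties see \cite{C2}, \cite{Bh}, and for the global problem see \cite{vHX}. To our knowledge, the local problem has remained open for slopes in $(0,1)$ of higher multiplicity, and for the joint action on all slopes when the dimension and the codimension of $X_0$ are arbitrary.

\subsection{The main result}
Our tool is the loop Steinberg cross-section of Nie \cite{N}. On it the Newton strata of a loop group are given by conditions on single coordinates, so one can approach a boundary point of a stratum along an explicit arc.

Let $k$ be a non-archimedean local field with uniformizer $\varpi$ and residue field $\BF_q \subseteq \BF$. For a perfect $\BF$-algebra $R$ let $\CO_R$ be the ring of series $\sum_{l \ge 0} [x_l] \varpi^l$ with $x_l \in R$ (ramified Witt vectors, or $R[[\varpi]]$). Put $L_R = \CO_R[1/\varpi]$ and let $\s$ be its Frobenius. Let $\bG$ be an unramified reductive group over $k$ whose derived group $\bG^\der$ is simply connected. Fix a Borel subgroup $\bB = \bT\bU$, with root system $\Phi$ and root subgroups $\bU_\g$. Let $\a_1, \dots, \a_r$ represent the $\s$-orbits of simple roots, let $s_i$ be the reflection in $\a_i$, and let $\o_i$ be the sum of the fundamental weights over the orbit of $\a_i$. Write $x_i(t)$ for the image of $\left(\begin{smallmatrix} 0 & -1 \\ 1 & t \end{smallmatrix}\right)$ under the homomorphism $\SL_2 \to \bG$ attached to $\a_i$. For $\mu \in X_*(\bT)$ the cross-section consists of the elements
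\[ g(a) = \varpi^\mu x_1(a_1) \cdots x_r(a_r), \qquad a = (a_1, \dots, a_r). \]
Fix a $\s$-conjugacy class $[b]$ with the same Kottwitz point as $\varpi^\mu$. Let $\nu$ be its dominant Newton point, and set
\[ n_i = \<\mu - \nu, \o_i\>, \qquad J = \{i;\ \<\nu, \a_i\> > 0\}. \]
By \cite[Theorem 0.1]{N}, $n_j \in \BZ$ for $j \in J$, and $g(a) \in [b]$ if and only if
\begin{equation} \label{stratum}
\val(a_i) \ge n_i \text{ for all } i, \text{ with equality for } i \in J.
\end{equation}

Let $\bJ_b$ be the $\s$-centralizer of $b \in \bG(L_\BF)$. Suppose that $E \supseteq \BF$ is a perfect field, $g \in \bG(L_E)$, and $h\i g \s(h) = b$ with $h \in \bG(L_{\bar E})$. The \emph{monodromy group} of $g$ is the image of
\[ \Gal(\bar E/E) \to \bJ_b(k), \qquad \tau \mapsto h\i \tau(h). \]
It is defined up to conjugacy. A \emph{deformation} of $a^\circ \in L_\BF^r$ is a point $a \in L_R^r$ which reduces to $a^\circ$ modulo the maximal ideal of $R$, where $R$ is the perfection of a complete noetherian local domain containing $\BF$. Its Newton point and its monodromy group are those of $g(a)$ over the fraction field of $R$.

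With products taken in increasing order, put
\[ \vp = \Big(\prod_{i \notin J} s_i\Big)\s, \qquad \theta_i = -\Big(\prod_{l < i,\ l \notin J} s_l\Big)(\a_i), \]
\[ \CD = \BZ\Phi^\vee \Big/ \Big( (q\vp - 1)\BZ\Phi^\vee + \sum_{n_i \in \BZ} \BZ \theta_i^\vee \Big). \]
The group $\CD$ is finite of order prime to $p$. In \S\ref{subsec:H} we define a maximal parahoric subgroup $\CK$ of $\bJ_b(k) \cap \bG^\der(L_\BF)$ and a surjection $\delta: \CK \to \CD$.

\begin{theorem} \label{main}
Let $a^\circ \in L_\BF^r$, and suppose that the Newton point $\nu_0$ of $g(a^\circ)$ satisfies $\<\nu - \nu_0, \o_i\> > 0$ for all $i$. Then the monodromy group of any deformation of $a^\circ$ with Newton point $\nu$ is conjugate to a subgroup of $\ker\delta$. For a suitable such deformation it equals $\ker\delta$.
\end{theorem}

\subsection{Consequences for $p$-divisible groups}
Let $X_0 \neq 0$ be bi-infinitesimal, with Newton polygon $\nu_0$ and $a$-number $a(X_0)$. Let $Z$ be any irreducible component of the stratum of a polygon $\nu$ in its universal deformation space. For a slope $\l$ of $\nu$, let $e_\l$ be its denominator and $m_\l e_\l$ the width of the corresponding edge. Then $\G_Z \subseteq \prod_\l \GL_{m_\l}(D_\l)$, where $D_\l$ is a central division algebra of degree $e_\l$ over $\BQ_p$. Let $\CO_\l$ be its maximal order. We call $\l$ \emph{separated} if its edge is disjoint from $\nu_0$, except possibly for one of its two endpoints.

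\begin{theorem} \label{pdiv}
(1) If $\l$ is separated, then the image of $\G_Z$ in $\GL_{m_\l}(D_\l)$ is conjugate to $\GL_{m_\l}(\CO_\l)$.

(2) Suppose that $\nu$ and $\nu_0$ meet only at their endpoints, and let $e$ be the greatest common divisor of the $e_\l$. Then $\G_Z$ is conjugate to a normal subgroup of
\[ \CK = \Big\{ (g_\l) \in \prod_\l \GL_{m_\l}(\CO_\l);\ \prod_\l \mathrm{Nrd}(g_\l) = 1 \Big\}. \]
The quotient is cyclic of order dividing $(p^e - 1)/(p-1)$, and has exactly this order if $a(X_0) = 1$.
\end{theorem}

\begin{remark}
Part (1) extends to arbitrary $X_0$, because its deformation space is formally smooth over that of its bi-infinitesimal part, see the proof of \cite[Theorem 3.2]{O1}. For the \'etale slope it contains \cite[Theorem 1.1 ii)]{L}. A slope of multiplicity one which does not occur in $X_0$ is always separated. So it also contains \cite[Theorem 1.1]{AN}, removes the restriction on the slope there, and gives the exact image.
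\end{remark}

Now give $X_0$ a principal quasi-polarization, and let $Z$ be a component of a stratum in the polarized deformation space. Put $m = m_{1/2} \ge 0$. The factor of slope $1/2$ is now a quaternionic unitary group of rank $m$. Let $\CK_{1/2}$ be a maximal parahoric subgroup of it whose reductive quotient is $\Sp_m(\BF_{p^2})$ for even $m$, and $\mathrm U_m(\BF_p)$ for odd $m$. Put $\CK_\l = \GL_{m_\l}(\CO_\l)$ for $\l < 1/2$.

\begin{theorem} \label{pol}
(1) If $\l \le 1/2$ is separated, then the image of $\G_Z$ in the factor of slope $\l$ is conjugate to $\CK_\l$.

(2) Suppose that $\nu$ and $\nu_0$ meet only at their endpoints. Then $\G_Z$ is conjugate to a normal subgroup of $\CK = \prod_{\l \le 1/2} \CK_\l$. The quotient is cyclic of order dividing
\[ \begin{cases} 1, & \text{if $m$ is even;} \\ p+1, & \text{if $m$ is odd and all $e_\l$ are even;} \\ \gcd(2, p+1), & \text{otherwise,} \end{cases} \]
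and has exactly this order if $a(X_0) = 1$.
\end{theorem}

\begin{remark}
Thus local monodromy can fail to be maximal. If $X_0$ is supersingular of height $6$ with $a(X_0) = 1$ and $\nu$ has slopes $1/3, 2/3$, the index in Theorem \ref{pdiv} is $p^2 + p + 1$. For the $p$-rank one stratum near a supersingular abelian surface with $a$-number one, the index in Theorem \ref{pol} is $2$ when $p$ is odd.

We do not determine which divisor of the stated order occurs when $a(X_0) > 1$, and we make no claim about slopes that are not separated.
\end{remark}

\subsection{Outline}
In \S 1 we state a version of Theorem \ref{main} for quotients of a Levi subgroup. In \S 2 we move the cross-section into that Levi subgroup. Three auxiliary computations occupy \S 3, and \S 4 combines them to prove the main result. Theorems \ref{pdiv} and \ref{pol} are deduced in \S 5.

For $p$-divisible groups, the coordinates on the cross-section go back to the Cayley--Hamilton method of Oort \cite{O1}. Achter and Norman \cite{AN} already used such coordinates to reach graded pieces of a monodromy group. The passage from $a$-number one to general $X_0$ follows Lau \cite{L}.

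\section{Preliminary}

\subsection{} \label{subsec:setup}
Fix $a^\circ \in L_\BF^r$ such that the Newton point $\nu_0$ of $g(a^\circ)$ satisfies $\<\nu - \nu_0, \o_i\> \ge 0$ for all $i$. We call $i$ \emph{free} if this inequality is strict. Applying \eqref{stratum} to $\nu_0$, we get $\val(a_i^\circ) \ge n_i$ for all $i$, and
\begin{equation} \label{free}
\val(a_i^\circ) > n_i \text{ if $i$ is free}, \qquad \val(a_j^\circ) = n_j \text{ if $j \in J$ is not free}.
\end{equation}
Indeed, in the second case $\nu - \nu_0$ is a non-negative combination of simple coroots other than $\a_j^\vee$, so that $\<\nu_0, \a_j\> \ge \<\nu, \a_j\> > 0$.

For a perfect field $E \supseteq \BF$ let $S(E)$ be the set of $a \in L_E^r$ satisfying \eqref{stratum}. Put $m_i(t) = x_i(t)$ for $i \notin J$ and $m_j(t) = \a_j^\vee(t\i)$ for $j \in J$, and define
\[ m(a) = \varpi^\mu m_1(a_1) \cdots m_r(a_r). \]
Let $a_i^* = 0$ for $i \notin J$, let $a_j^* = \varpi^{n_j}$ for free $j \in J$, and let $a_j^* = a_j^\circ$ for the other $j \in J$. From now on we take
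\[ b = m(a^*), \qquad F = \Ad(b) \circ \s. \]

Identify the apartment of $\bT$ with $X_*(\bT)_\BR$ so that $\varpi^\chi$ is the translation by $\chi$. Then $\bU_\g(t)$ fixes a point $v$ if and only if $\val(t) \ge \<v, \g\>$. Let $c = s_1 \cdots s_r$. As in \cite[Lemma 1.3]{N}, choose $y'$ with $\mu - \nu = y' - c\s(y')$. Put
\[ y_i = s_{i+1} \cdots s_r \s(y'), \qquad y = \mu + y_0 = y' + \nu. \]
Pairing $\mu - \nu = y' - y_0$ with $\o_i$ gives $\<y_i, \a_i\> = n_i$. Hence, for $a \in S(E)$, both $x_i(a_i)$ and $m_i(a_i)$ carry $y_i$ to $y_{i-1} = y_i - n_i\a_i^\vee$. In particular $b\s(y') = y' + \nu$. The linear part of $b\s$ is $\vp$, which fixes $\nu$. So $b\s(y) = y + \nu$, and $b$ does have Newton point $\nu$.

\subsection{}
Let $\bM$ be the centralizer of $\nu$ in $\bG^\der$. Let $\bN$ and $\bN^-$ be the unipotent radicals of the standard parabolic subgroup with Levi factor $\bM$ and of its opposite. For $d \ge 0$ let $P_d \subseteq \bG^\der(L_E)$ be the Moy--Prasad subgroup of depth $d$ at $y$, see \cite{MP}. Write $M_d, N_d, N_d^-$ for its intersections with $\bM, \bN, \bN^-$. Then $[P_d, P_{d'}] \subseteq P_{d+d'}$, and $P_d = N_d M_d N_d^-$ for $d > 0$. Choose $\e > 0$ with $\e \le \<\nu, \a_j\>$ for all $j \in J$. Since $b\s(y) = y + \nu$, we have
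\begin{equation} \label{contract}
F(M_d) = M_d, \qquad F(N_d) \subseteq N_{d+\e}, \qquad F\i(N_d^-) \subseteq N^-_{d+\e}.
\end{equation}

The element $\vp$ is a twisted Coxeter element for the root system $\Phi_\bM$, so it fixes no non-zero vector of $\BQ\Phi_\bM$. The $\theta_i$ with $i \notin J$ are exactly the negative roots $\theta \in \Phi_\bM$ with $\vp\i(\theta) > 0$. They form a closed set, and they are linearly independent because $\theta_i \in -\a_i + \sum_{l < i} \BZ\a_l$. So their root subgroups commute. The roots in a $\vp$-orbit sum to zero, so both signs occur among them. Therefore every $\vp$-orbit in $\Phi_\bM$ contains some $\theta_i$ with $i \notin J$.

For $a \in S(E)$ put $\ell(a) = m(a) b\i$. As $x_i(t) x_i(0)\i = \bU_{-\a_i}(\pm t)$, we have
\begin{equation} \label{ell}
\ell(a) = \ell_1 \cdots \ell_r, \qquad \ell_i = \begin{cases} \bU_{\theta_i}(c_i a_i), & i \notin J; \\ \theta_i^\vee(a_i/a_i^*), & i \in J. \end{cases}
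\end{equation}
Here $c_i \in L_\BF^\times$ is a constant. Its valuation is $\<y, \theta_i\> - n_i$, since $\<y_{i-1}, -\a_i\> = n_i$. So $\ell_i$ has depth $\val(a_i) - n_i$ for $i \notin J$, and $\ell(a) \in M_0$.

\subsection{} \label{subsec:H}
Let $\pi: \bM \to \bH$ be a surjection of reductive groups over $k$ which maps each root subgroup either isomorphically or trivially. Let $X$ be the cocharacter lattice of $\pi(\bT \cap \bM)$, and regard $\Phi_\bH$ as a subset of $\Phi_\bM$. We denote a cocharacter and its image in $X$ by the same symbol. Let $J^*$ be the set of free elements of $J$, and put
\[ I^* = J^* \cup \{i \notin J;\ \a_i \in \Phi_\bH\}. \]

\begin{definition}
We call $\pi$ \emph{admissible} if every $i \in I^*$ is free, and $X$ is spanned by the $\s^t(\a_i^\vee)$ with $i \in I^*$ and $t \in \BZ$.
\end{definition}

The automorphism $F$ descends to $\bH$ and preserves the Moy--Prasad filtration $(H_d)$ at $y$. Let $\bar H = H_0/H_{0+}$, with root system $\Phi_0$ and Borel subgroup $\bar T \bar U$ coming from $\bB$. For $d > 0$, the vector space $\fh_d = H_d/H_{d+}$ is the sum of the root spaces for $\g \in \Phi_\bH$ with $\<y, \g\> + d \in \BZ$, together with $\ft = X \otimes \BF$ if $d \in \BZ$. By \eqref{ell}, a root $\theta_i \in \Phi_\bH$ occurs in depth $d$ if and only if $n_i + d \in \BZ$. Let $\bar U_\theta \subseteq \bar H$ be the product of the root subgroups of the $\theta_i$ with $i \in I^* - J$ and $n_i \in \BZ$. Thus $\bar U_\theta = F(\bar U) \cap \bar U^-$.

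The image of $y$ is the only $F$-fixed point in the apartment of the adjoint group of $\bH$. So it is a vertex in the building of $\bH(L_\BF)^F$, and $\CK_\bH = H_0^F$ is a maximal parahoric subgroup.

Let $\bar H_+^F$ be the subgroup of $\bar H^F$ generated by unipotent elements. It is the image of the $F$-fixed points of the simply connected cover of the derived group \cite[Theorem 12.4]{St}. By \cite[1.23 and 5.2]{DL},
\[ \bar T^F \cong X/(q\vp - 1)X, \qquad \bar H^F/\bar H^F_+ \cong X / \big((q\vp - 1)X + \BZ\Phi_0^\vee\big). \]
For $j \in J$ let $t_j \in \bar T^F$ be the class of $\theta_j^\vee$. Dividing $\bar H^F$ by $\bar H_+^F$ and the $t_j$ with $j \in J^*$, we obtain a surjection
\[ \delta: \CK_\bH \to \CD_\bH = X \Big/ \Big( (q\vp - 1)X + \sum_{i \in I^*,\ n_i \in \BZ} \BZ\theta_i^\vee \Big). \]
Here we used that $\vp$ acts on $\bar T^F$ as $q\i$, and that each $\vp$-orbit in $\Phi_0$ contains some $\theta_i$.

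\begin{theorem} \label{quot}
Suppose that $\pi$ is admissible.

(1) The monodromy group of any deformation of $a^\circ$ with Newton point $\nu$ has a conjugate $\G \subseteq M_0^F$ with $\pi(\G) \subseteq \ker\delta$.

(2) For the deformation \eqref{arc} below, $\pi(\G) = \ker\delta$.
\end{theorem}

If all indices are free, then the identity of $\bM$ is admissible, with $X = \BZ\Phi^\vee$. So Theorem \ref{main} is the case $\bH = \bM$, $\CK = M_0^F$ of Theorem \ref{quot}.

\subsection{}
We will use the elimination procedure of \cite[Corollary 3.4]{N} twice, so we state it abstractly. Let $\psi$ be a twisted Coxeter element for a root system $\Psi$, such as $c\s$ or $\vp$. Let $\CU = \prod_{\g \in \Psi^+} \CU_\g$ be a group, where the $\CU_\g$ are possibly trivial subgroups with $[\CU_\g, \CU_{\g'}] \subseteq \prod_{i, j \ge 1} \CU_{i\g + j\g'}$. Let $\phi$ be an element of a larger group such that $\phi\, \CU_\g\, \phi\i \subseteq \CU_{\psi(\g)}$ whenever $\psi(\g) > 0$. Put $\Lambda = \{\g \in \Psi^+;\ \psi(\g) < 0\}$ and $\CV = \prod_{\g \in \Lambda} \CU_\g$.

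\begin{lemma} \label{cross}
Every element of $\phi\,\CU$ is $\CU$-conjugate to an element of $\phi\,\CV$.
\end{lemma}
\begin{proof}
Let $C_0 = \Psi^+$, and let $C_{n+1}$ be the set of positive roots in $\psi(\BZ_{\ge 1}\g + \BZ_{\ge 0}\Lambda)$ for some $\g \in C_n$. By a theorem of Malten \cite{M}, in the form \cite[Theorem 3.3]{N}, $C_n$ is empty for large $n$. Let $\CU^n$ be generated by the $\CU_\g$ with $\g \in C_n$. For $v \in \CV$, $\g \in C_n$ and $u \in \CU_\g$, write $vuv\i = u'v'$, where $v' \in \CV$ and $u'$ involves only roots in $\BZ_{\ge 1}\g + \BZ_{\ge 0}\Lambda$ outside $\Lambda$. Then $\phi v u = (\phi u' \phi\i) \phi v'v$. Hence $\phi\,\CV\,\CU^n \subseteq \CU^{n+1}\phi\,\CV$, and the latter set is conjugate into $\phi\,\CV\,\CU^{n+1}$.
\end{proof}

\section{The Levi case}
We show that $g(a)$ is $\s$-conjugate to $m(a)$ up to a small error, and that the error depends on the coordinates with a delay. For $a, a' \in S(E)$ and $d > 0$, write $a \equiv_d a'$ if $\val(a_i - a_i') \ge n_i + d$ for all $i$. Note that $\s$-conjugating $ub$ by $h$ replaces $u$ by its \emph{$F$-conjugate} $h\i u F(h)$.

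\begin{lemma} \label{gauss}
For $a \in S(E)$ we have $g(a)b\i \in N_0\, \ell(a)\, N_0^-$. If $a \equiv_d a'$, then $g(a)b\i \equiv g(a')b\i \bmod P_d$.
\end{lemma}
\begin{proof}
For $j \in J$, a computation in $\SL_2$ gives
\[ x_j(a_j) = \bU_{\a_j}(-a_j\i)\, m_j(a_j)\, \bU_{-\a_j}(a_j\i). \]
The left factor fixes $y_{j-1}$ and the right factor fixes $y_j$. All factors of $g(a)$ and $m(a)$ other than the $j$-th lie in the Levi subgroup obtained by omitting the orbit of $\a_j$. So moving $\bU_{\a_j}(-a_j\i)$ to the far left produces an element of $\bN(L_E)$ fixing $y$. Likewise, moving $\bU_{-\a_j}(a_j\i)$ to the far right, past $b\i$, produces an element of $N_0^-$. Doing this for each $j \in J$ in turn proves the first statement.

For the second, $x_i(a_i) = x_i(a_i') \bU_{\a_i}(a_i - a_i')$. The last factor has depth at least $d$ at $y_i$, and $\varpi^\mu x_1(a_1') \cdots x_i(a_i')$ carries $y_i$ to $y$.
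\end{proof}

\begin{proposition} \label{levi}
There are elements $\zeta(a) \in M_\e$ for $a \in S(E)$, compatible with extensions of $E$, such that

(1) $g(a)b\i$ is $F$-conjugate over $E$ to $\ell(a)\zeta(a)$;

(2) if $a \equiv_d a'$, then $\zeta(a) \equiv \zeta(a') \bmod M_{d+\e}$.
\end{proposition}
\begin{proof}
For $u = n m n^- \in N_0 M_0 N_0^-$ put $\Theta(u) = n\i u F(n) = m n^- F(n)$. Suppose $n \in N_s$. By \eqref{contract} we can write
\[ \tag{a} n^- F(n) (n^-)\i = n' m' n'' \in N_{s+\e} M_{s+\e} N^-_{s+\e}. \]
Then $\Theta(u) = (m n' m\i)(m m')(n'' n^-)$. Start from $u = g(a)b\i$ and iterate $\Theta$. The conjugating elements converge, and the iterates converge to $\ell(a)\zeta(a) n_\infty^-$. Here $n_\infty^- \in N_0^-$, and $\zeta(a)$ is the product of the successive elements $m'$. The inverse of $\Ad(\ell(a)\zeta(a)) \circ F$ contracts $N_0^-$, so a further $F$-conjugation by an element of $N_0^-$ removes $n_\infty^-$. This proves (1).

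Suppose two elements of $N_0M_0N_0^-$ are congruent modulo $P_d$. Since $P_d = N_dM_dN_d^-$ is normal in $P_0$, so are their three components, and hence their images under $\Theta$. The two elements $F(n)$ lie in $P_\e$ and are congruent modulo $P_{d+\e}$. As $[P_d, P_\e] \subseteq P_{d+\e}$, the two left hand sides of (a) are congruent modulo $P_{d+\e}$, and so are the two elements $m'$. Now (2) follows from Lemma \ref{gauss}.
\end{proof}

By Lang's theorem, $\ell(a)\zeta(a) = hF(h)\i$ for some $h \in M_0$ defined over $\bar E$. So the monodromy group of $g(a)$ is the image of the continuous homomorphism $\tau \mapsto h\i\tau(h) \in M_0^F$. Its image under $\pi$ is obtained in the same way from $\pi(\ell(a)\zeta(a)) \in H_0$.

\begin{remark}
The criterion \eqref{stratum} is stated in \cite{N} for the residue field $\bar\BF_q$, and we use it for all algebraically closed fields. This is legitimate. The conditions \eqref{stratum} for the various $\nu$ involve only valuations, so they partition $L_E^r$ for every $E$. Proposition \ref{levi}, whose proof works for any $a_j^* \in L_\BF$ of valuation $n_j$, shows that $g(a)$ has Newton point $\nu$ for $a \in S(E)$.
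\end{remark}

\section{A digression}
We now prove three independent lemmas. Throughout, $\pi$ is admissible.

\subsection{}
The first lemma gives a contraction towards the boundary of the stratum which is realized by $\s$-conjugation on $m(a)$. It is what makes a local statement accessible.

\begin{lemma} \label{weights}
There exist $\chi \in \BZ\Phi^\vee$ and integers $w_i \ge 0$, with $w_i > 0$ for $i \in I^*$ and $w_j = 0$ for $j \in J - J^*$, such that for all $z \in E^\times$ and $a \in S(E)$,
\[ \chi([z])\, m(a)\, \s(\chi([z]))\i = m([z]^{w_1}a_1, \dots, [z]^{w_r}a_r). \]
\end{lemma}
\begin{proof}
Given numbers $w_i$, put
\[ \chi = \sum_{t \ge 1} (q\s)^{-t} \sum_l w_l \a_l^\vee, \qquad \chi_i = \chi + \sum_{l \le i} w_l \a_l^\vee. \]
Then $\chi_0 = \chi$ and $\chi_r = q\s(\chi)$. When these data are integral, the equality
\[ \chi_{i-1}([z])\, m_i(a_i)\, \chi_i([z])\i = m_i([z]^{w_i}a_i) \]
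always holds for $i \in J$. It holds for $i \notin J$ provided that $\<\chi_i, \a_i\> = w_i$, that is, $\chi_{i-1} = s_i(\chi_i)$. As we may clear denominators, it suffices to find a rational solution of these linear equations with the stated signs. They read
\[ \tag{a} \sum_l A_{il} w_l = 0 \quad (i \notin J), \qquad A_{il} = \sum_{t \ge 1} q^{-t}\<\s^{-t}(\a_l^\vee), \a_i\> + A_{il}^\infty, \]
where $A_{il}^\infty$ equals $\<\a_l^\vee, \a_i\>$, $1$, $0$ for $l < i$, $l = i$, $l > i$ respectively. For $l \neq i$ we have $A_{il} \le 0$, with strict inequality exactly when the orbits of $\a_i$ and $\a_l$ are joined in the Dynkin diagram. In that case we call $i$ and $l$ adjacent.

Let $A$ be the square matrix $(A_{il})_{i, l \notin J}$, and let $q$ vary in the real interval $[2, \infty]$. At $q = \infty$ it is unitriangular. For finite $q$ it is invertible, since a solution of (a) vanishing on $J$ gives $\chi = q\vp(\chi)$, hence $\chi = 0$ and $w = 0$. Write $A = C - B$, where $C$ is a large scalar independent of $q$ and $B$ has non-negative entries. The spectral radius of $B$ depends continuously on $q$, and equals $C - 1$ at $q = \infty$. It is an eigenvalue of $B$ by the Perron--Frobenius theorem, so it never equals $C$. Hence it is less than $C$, and $A\i = \sum_n C^{-n-1}B^n$ has non-negative entries. Thus, if we put $w_j = 1$ on $J^*$ and $w_j = 0$ on $J - J^*$, then (a) has a non-negative rational solution.

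Suppose $w_i = 0$ for some $i \in I^* - J$. Let $\Delta \subseteq I^*$ be the connected component of $i$ in the complement of $J$. By (a), $w$ vanishes on $\Delta$ and on all indices adjacent to it. So none of the latter is free. Let $v$ be the part of $\nu - \nu_0$ involving the simple coroots which belong to $\Delta$. It is a positive combination of them, because $\Delta$ consists of free indices. For each simple root $\a$ belonging to $\Delta$ we have $\<v, \a\> = \<\nu - \nu_0, \a\> = -\<\nu_0, \a\> \le 0$. This contradicts the positive definiteness of the Cartan matrix.
\end{proof}

\subsection{}
The second lemma treats depth zero. Let $Y \to \bar U_\theta \times \BG_m^J$ be the pullback of the $\bar H^F$-torsor $h \mapsto hF(h)\i$ along the map $(u, (z_j)) \mapsto u\prod_{j} \theta_j^\vee(z_j)$.

\begin{lemma} \label{zero}
(1) The monodromy group of $Y$ over $\bar U_\theta \times \BG_m^{J^*}$ contains $\bar H^F_+$ and the elements $t_j$ with $j \in J^*$.

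(2) The $\CD_\bH$-torsor induced by $Y$ is trivialized by extracting roots of order prime to $p$ of the $z_j$ with $j \in J - J^*$.
\end{lemma}
\begin{proof}
Over the $j$-th copy of $\BG_m$, the torsor comes from the Lang isogeny of $\bar T$, and its monodromy group is generated by $t_j$. An abelian cover of $\bar U_\theta \times \BG_m^J$ of order prime to $p$ is a Kummer cover, determined by its restrictions to these copies of $\BG_m$. This proves (2). For (1), it remains to show that the monodromy group over $\bar U_\theta$ contains $\bar H^F_+$.

By Lemma \ref{cross}, the generic point of $F(\bar U)$ is $F$-conjugate, over its perfected function field, to a point of $\bar U_\theta$. As $\bar H_+^F$ is normal, it suffices to prove the claim for the torsor
\[ Y' = \{h \in \bar H;\ hF(h)\i \in F(\bar U)\} \to F(\bar U). \]
The group $\bar T^F \ltimes (\bar U \cap F(\bar U))$ acts on $Y'$ from the left. The quotient is the Deligne--Lusztig variety of the pair $\bar T \subseteq \bar T\bar U$, see \cite[\S 1]{DL}. By Lusztig's criterion \cite{BR}, this variety is irreducible unless $\bar T\bar U$ lies in a proper $F$-stable parabolic subgroup. The latter cannot happen, because the sum of the roots in its unipotent radical would be a non-zero $\vp$-fixed vector.

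Hence the abelian group $\bar T^F$ permutes the components of $Y'$ transitively. The action of $\bar H^F$ commutes with this one, so it factors through a quotient of $\bar T^F$, whose order is prime to $p$. Thus unipotent elements stabilize each component.
\end{proof}

\subsection{}
The third lemma treats positive depth. We extend scalars to an algebraically closed field containing $\BF$. Let $\bar u \in \bar U_\theta$ have all its coordinates non-zero, let $\bar t \in \bar T$, and put $F' = \Ad(\bar u\bar t) \circ F$.

\begin{lemma} \label{span}
Let $d > 0$, and let $W \subseteq \fh_d$ be a subspace with $F'(W) = W$ which contains the root spaces of all $\theta_i$, $i \notin J$, occurring in $\fh_d$. Then $W$ contains all root spaces of $\fh_d$. If $d \in \BZ$, then $W \cap \ft$ is $F$-stable and contains the image of $\Phi_0^\vee$.
\end{lemma}
\begin{proof}
Let $f$ be the linear form on $\BQ\Phi_\bM$ with $f(\vp(v)) - f(v) = \mathrm{ht}(v)$, where $\mathrm{ht}$ is the height. For $i \notin J$ we have $\theta_i = \vp(\o_i') - \o_i'$, where $\o_i'$ is the analogue of $\o_i$ for $\Phi_\bM$. So $f(\theta_i) = \mathrm{ht}(\o_i') > 0$, and $\Ad(\bar u)$ can only increase the values of $f$ on weights. Let $e_\g$ denote root vectors.

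Let $\g > 0$. Since $\bar u \in F(\bar U)$, the vector $F'(e_\g)$ involves only roots in $\vp(\Phi_\bH^+)$. Each of them is either some $\theta_i$, or a positive root $\g'$ with $f(\g') \ge f(\vp(\g)) > f(\g)$. By descending induction on $f(\g)$ we get $F'(e_\g) \in W$, and hence $e_\g \in W$.

Let $\g < 0$. Since $\bar u \in \bar U^-$, the vector $F'^{-1}(e_\g)$ involves only roots $\vp\i(\g')$ with $\g' < 0$ and $f(\g') \ge f(\g)$. Either $\vp\i(\g')$ is positive, or
\[ f(\vp\i(\g')) = f(\g') - \mathrm{ht}(\vp\i(\g')) > f(\g). \]
A second descending induction gives $e_\g \in W$.

Now let $d \in \BZ$, so that $\fh_d$ is the adjoint representation of $\bar H$. On $\ft$ the maps $F'$ and $F$ agree modulo root spaces, so $W \cap \ft$ is $F$-stable. For $\theta_i \in \Phi_0$, the vector $\Ad(\bar u)e_{-\theta_i}$ is the image under $F'$ of a root vector, so it lies in $W$. As the $\theta_l$ are linearly independent, its $\ft$-component is a non-zero scalar times the image of $\theta_i^\vee$. Finally, each $\vp$-orbit in $\Phi_0$ contains some $\theta_i$.
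\end{proof}

\section{Proof of Theorem \ref{quot}}

\subsection{}
Let $a \in L_R^r$ be a deformation of $a^\circ$ with Newton point $\nu$. By \eqref{ell}, the image of $\ell(a)\zeta(a)$ in $\bar H$ has the form $u\prod_{j \in J}\theta_j^\vee(z_j)$, where $u \in \bar U_\theta$ and $z_j$ is the reduction of $a_j/a_j^*$ modulo $\varpi$. For $j \in J - J^*$ we have $a_j^* = a_j^\circ$. So $z_j$ is a principal unit of the henselian ring $R$, and it has roots of all orders prime to $p$. Now (1) follows from Lemma \ref{zero} (2).

\subsection{}
We turn to (2). Take indeterminates $\tau_{i,l}$ for $i \in I^*$ and integers $l \ge n_i$, and call $l - n_i$ the depth of $\tau_{i,l}$. Let $\k$ be the perfect closure of $\BF(\tau_{i,l})$. Define $\k_0$ and $\k_{<d}$ in the same way, using the indeterminates of depth $0$ and of depth less than $d$. Let $R$ be the perfection of $\k[[z]]$ and $E$ its fraction field. With $\chi$ and $w_i$ as in Lemma \ref{weights}, set
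\begin{equation} \label{arc}
a_i = a_i^\circ + [z]^{w_i}\sum_{l \ge n_i} [\tau_{i,l}]\varpi^l \quad (i \in I^*), \qquad a_i = a_i^\circ \quad (i \notin I^*).
\end{equation}
This is a deformation of $a^\circ$, because $w_i > 0$ on $I^*$. By \eqref{free} it lies in $S(E)$.

Put $\tilde a_i = [z]^{-w_i}a_i$ and $t = \chi([z])$. By Lemma \ref{weights}, $\ell(a) = t\,\ell(\tilde a)F(t)\i$. So $\pi(\ell(a)\zeta(a))$ is $F$-conjugate over $E$ to
\[ v(a) = \pi\big(\ell(\tilde a) \cdot F(t)\i\zeta(a)F(t)\big) \in H_0. \]
Write $v(a) = hF(h)\i$, and let $\G \subseteq \CK_\bH$ be the closed subgroup of all $h\i\tau(h)$ with $\tau \in \Gal(\bar E/E)$. By part (1), it suffices to show that $\G \supseteq \ker\delta$.

We embed $\bar E$ in the algebraically closed field $\bar\k((z^\BQ))$ of Hahn series. The group $\Gal(\bar\k/\k)$ acts on this field through the coefficients, and fixes $E$. We will only use these automorphisms.

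By \eqref{free} and \eqref{ell}, the image $\bar v$ of $v(a)$ in $\bar H$ does not involve $z$ or $a^\circ$. It is the product of the elements $\bU_{\theta_i}(\bar c_i\tau_{i,n_i})$ for $i \in I^* - J$ with $n_i \in \BZ$, where $\bar c_i \in \BF^\times$, and $\theta_j^\vee(\tau_{j,n_j})$ for $j \in J^*$. So it comes from the generic point of $\bar U_\theta \times \BG_m^{J^*}$, and the image $\bar h$ of $h$ lies in $\bar H(\overline{\k_0})$. As $\Gal(\bar\k/\k)$ surjects onto $\Gal(\overline{\k_0}/\k_0)$, Lemma \ref{zero} (1) shows that the image of $\G$ in $\bar H^F$ contains that of $\ker\delta$.

\subsection{}
It remains to prove $\G \supseteq H_{0+}^F$. For $d > 0$ let $\G_d$ be the image of $\G \cap H_d$ in $\fh_d^F$. Since $\G$ is closed, we need only show that $\G_d = \fh_d^F$ for all $d$.

Define $a'$ by dropping the indeterminates of depth at least $d$ from \eqref{arc}. Then $a \equiv_d a'$. By Proposition \ref{levi} (2), $\zeta(a) \equiv \zeta(a') \bmod M_{d+}$. So \eqref{ell} shows that $v(a)v(a')\i$ lies in $H_d$, with class
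\[ \sum_{i \in I^*,\ n_i + d \in \BZ} \tau_{i, n_i+d}\, \varepsilon_i, \qquad \varepsilon_i \in \fh_d \otimes \k_0. \]
For $i \notin J$, the vector $\varepsilon_i$ spans the root space of $\theta_i$, because the root subgroups of the $\theta_l$ commute. For $j \in J^*$, it is congruent modulo root spaces to $\tau_{j,n_j}\i\theta_j^\vee$.

Write $v(a') = h'F(h')\i$ with $h'$ defined over the algebraically closed field $\overline{\k_{<d}}((z^\BQ))$. Multiplying $h'$ on the right by an element of $H_0^F$, we may assume that $h = h'u$ with $u \in H_d$. Then $uF(u)\i = h'^{-1}v(a)v(a')\i h'$. So the class $[u] \in \fh_d$ satisfies
\[ \tag{a} [u] - F[u] = \sum_i \tau_{i,n_i+d}\, \Ad(\bar h\i)\varepsilon_i, \]
and is defined over $\bar\k$. Let $K = \k \cdot \overline{\k_{<d}}$. Each $\tau \in \Gal(\bar\k/K)$ fixes $h'$, so that $\tau[u] - [u] \in \G_d$.

Consider a homomorphism $\fh_d^F \to \BF_p$ which kills $\G_d$. It has the form $\mathrm{tr}_{\BF_q/\BF_p} \circ \xi$ for an $F$-invariant linear form $\xi$ on $\fh_d$. By (a), the element
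\[ \sum_i \tau_{i,n_i+d}\, \xi(\Ad(\bar h\i)\varepsilon_i) \]
is of the form $x - x^p$ with $x \in K$. But it is a linear form, with coefficients in $\overline{\k_{<d}}$, in some of the indeterminates that generate $K$ over $\overline{\k_{<d}}$. A non-zero linear form has a simple pole at infinity, and is not of the form $x - x^p$, even in the perfect closure. Hence $\xi(\Ad(\bar h\i)\varepsilon_i) = 0$ for all $i$. Let $W_d$ be the common kernel of all $F$-invariant linear forms with this vanishing property. We have shown that
\[ \tag{b} \G_d \supseteq W_d^F. \]

The space $W = \Ad(\bar h)(W_d \otimes \bar\k)$ contains the $\varepsilon_i$. It is stable under $\Ad(\bar v) \circ F$, since $\bar vF(\bar h) = \bar h$. So Lemma \ref{span} applies to it. If $d \notin \BZ$, then $W$ is the whole space, and $\G_d = \fh_d^F$ by (b).

Let $d \in \BZ$. Then $W$ contains all root spaces and the image of $\Phi_0^\vee$. In particular it is $\Ad(\bar H)$-stable, so $W = W_d \otimes \bar\k$. It also contains the images of the $\vp^t(\theta_j^\vee)$ for $j \in J^*$ and $t \in \BZ$. For $\g \in \Phi_\bH - \Phi_0$ choose $0 < d' < 1$ with $\<y, \g\> + d' \in \BZ$. Then the image of $\g^\vee$ lies in $[\fh_{d'}, \fh_{d-d'}]$. The commutator in $H_0$ induces this bracket, which is bilinear and $F$-equivariant. So by the non-integral case,
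\[ \tag{c} \G_d \supseteq [\fh_{d'}, \fh_{d-d'}]^F. \]
Finally, $\vp^t(\theta_j^\vee) \equiv -\s^t(\a_j^\vee) \bmod \BZ\Phi_\bM^\vee$. As $\pi$ is admissible, $X$ is spanned by $\Phi_\bH^\vee$ and the $\vp^t(\theta_j^\vee)$ with $j \in J^*$. Thus the $F$-stable subspaces in (b) and (c) span $\fh_d$, and $\G_d = \fh_d^F$. This proves Theorem \ref{quot}. \qed

\section{Applications}
We prove Theorems \ref{pdiv} and \ref{pol} together. Let $X_0$ have height $n$ and dimension $d$. Take $k = \BQ_p$, and $\bG = \GL_n$ or $\bG = \GSp_n$ with $n = 2d$, with the usual numbering of simple roots. Let $\mu = (1^{n-d}, 0^d)$. We use covariant Dieudonn\'e modules, with operators $\sF$ and $\sV$, and slopes are those of $\sF$. An index $i$ is free exactly when the polygons $\nu$ and $\nu_0$ do not meet over the abscissa $n - i$.

Let $\CX$ be the universal (polarized) deformation over $A = \BF[[t_1, \dots, t_N]]$. Let $V_\nu \subseteq \Spec A$ be the reduced closed subscheme where the Newton polygon lies on or above $\nu$. The following facts hold in both settings.

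(i) If $a(X_0) = 1$, then $V_\nu$ is regular, and so irreducible \cite[\S 3]{O1}.

(ii) Every component of $V_\nu$ has generic polygon $\nu$ and generic $a$-number at most one. Its dimension depends only on $\nu$, and drops strictly when $\nu$ is raised \cite{O2}; see also \cite[Theorem 2.1]{L}.

(iii) On an irreducible noetherian base, the locus where the polygon differs from the generic one is empty or of pure codimension one \cite[Theorem 4.1]{dJO}.

(iv) On a connected normal noetherian base with constant polygon, the monodromy is a continuous representation of the fundamental group \cite{OZ}. So the monodromy group of the generic point is compact, and contains a conjugate of that of any point.

\subsection{} \label{subsec:one}
Assume first that $a(X_0) = 1$.

\begin{lemma} \label{normal}
Let $R$ be the perfection of $A$. The Dieudonn\'e module $P$ of $\CX_R$ has a basis, symplectic in the polarized case, in which $\sF = g(a)\s$ with $a \in \CO_R^r$.
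\end{lemma}
\begin{proof}
By \cite[(1.12)--(1.15), Lemmas 2.2 and 2.3]{O1}, the universal display can be put in normal form. In particular there is $v \in P$ such that $v, \sF v, \dots, \sF^{d-1}v$ give a basis of $P/\sV P$, and span an isotropic submodule in the polarized case. Then $\sF v, \dots, \sF^dv$ give a basis of $\sF P/pP$. At the closed point, $\sV$ is nilpotent on $P/\sF P$, and its cokernel is generated by $v$. By Nakayama's lemma, the vectors $f_i = \sV^{n-d-i}v$ for $1 \le i \le n-d$ give a basis of $P/\sF P$.

In the unpolarized case, put $f_{n-d+i} = \sF^iv$ for $1 \le i \le d$. In the polarized case, the relation $\<\sF x, x'\> = \s\<x, \sV x'\>$ shows that the spans of $f_1, \dots, f_d$ and of $\sF v, \dots, \sF^dv$ are both Lagrangian, and that $\sF v$ is orthogonal to $f_2, \dots, f_d$. We complete $f_1, \dots, f_d$ by the dual basis $f_d', \dots, f_1'$ of the second span. Then $\sF v$ is a unit times $f_1'$.

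In both cases $\sF = \varpi^\mu u\s$, with $u$ in $\GL_n(\CO_R)$ or $\Sp_n(\CO_R)$ respectively. Moreover, $u$ moves the lines spanned by $f_1, \dots, f_r$ in the same way as $\dot c = x_1(0) \cdots x_r(0)$. Hence $u \in \dot c\,\bB(\CO_R)$. As $R$ is strictly henselian, Lang's theorem for the torus lets us rescale the basis so that $u \in \dot c\,\bU(\CO_R)$. Since $\mu$ is dominant, Lemma \ref{cross} applies to $\phi = \varpi^\mu\dot c\s$ and $\CU = \bU(\CO_R)$. In this case $\phi\,\CV$ is the set of all $g(a)\s$ with $a \in \CO_R^r$.
\end{proof}

Let $a^\circ$ be the reduction of this point $a$, and let $\pi$ be admissible. By (i) we have $Z = V_\nu$. Restricting $a$ to $V_\nu$, we get $\pi(\G_Z) \subseteq \ker\delta$ from Theorem \ref{quot} (1).

Conversely, take the deformation $a$ of \eqref{arc}. As $n_i \ge 0$, its coordinates are Witt vectors over $\k[[z]]$. The matrix $u = \s\i(x_1(a_1) \cdots x_r(a_r))$ defines a display over $\k[[z^{1/p}]]$, polarized in the symplectic case. Its Frobenius $u\varpi^\mu\s$ is conjugate to $g(a)\s$. Its special fibre is the display of $X_0 \otimes \k$, so it is nilpotent. By \cite{Z}, it gives a deformation of $X_0 \otimes \k$, and hence a local homomorphism $A \to \k[[z^{1/p}]]$. The generic point maps into the open stratum of $V_\nu$, which is normal by (i). By (iv) and Theorem \ref{quot} (2), $\pi(\G_Z)$ contains a conjugate of $\ker\delta$. Since $\ker\delta$ is compact and open, we conclude that, up to conjugacy,
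\begin{equation} \label{exact}
\pi(\G_Z) = \ker\delta \qquad \text{if } a(X_0) = 1.
\end{equation}

\subsection{}
Now let $X_0$ be arbitrary, and replace $Z$ by its closure. We argue as in \cite[Corollary 2.3 and \S 5]{L}.

Let $Z'$ be a component of some $V_{\nu'}$ with $\nu' \neq \nu_0$. It contains the closed point. So by (iii) it contains an irreducible divisor with a higher generic polygon $\nu''$, and by (ii) this divisor is a component of $V_{\nu''}$. Iterating, we find that $Z$ contains a generic point $\eta$ of $V_{\nu_0}$. By (ii), $\CX_\eta$ has polygon $\nu_0$ and $a$-number one.

Let $\BF'$ be an algebraic closure of the residue field at $\eta$. Taylor expansion $t_i \mapsto t_i(\eta) + t_i'$ defines a local homomorphism
\[ A_\eta \to A' = \BF'[[t_1', \dots, t_N']]. \]
The (polarized) Kodaira--Spencer map of $\CX$ is an isomorphism at the closed point, hence on all of $\Spec A$. It follows that $\CX_{A'}$ is the universal deformation of its special fibre. As $\BF$ is perfect, a regular system of parameters of $A_\eta$ has linearly independent differentials at $\eta$. So it maps to part of a regular system of parameters of $A'$, and $A_\eta \to A'$ is faithfully flat.

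The preimage $V_\nu'$ of $V_\nu$ in $\Spec A'$ is irreducible by (i), and it contains a point over the generic point of $Z$. Hence its generic point maps to that of $Z$. By \eqref{exact}, $\pi(\G_Z)$ contains $\ker\delta$, up to conjugacy.

For the upper bound, note that $\G_Z \subseteq \bG^\der$. This is clear in the polarized case. Otherwise it holds because the determinant of the universal display \cite[(1.12)]{O1} is constant. For the groups $\bH$ used below, $\bH^\der$ is simply connected. The group $\bar H_+^F$ lies in no proper $F$-stable parabolic subgroup of $\bar H$, so the vertex $y$ is the only point fixed by $\ker\delta$ in the reduced building of $\bH(L_\BF)^F$. The compact group $\pi(\G_Z)$ has a fixed point, so it fixes $y$, and therefore lies in $\CK_\bH$. Thus, up to conjugacy,
\begin{equation} \label{between}
\ker\delta \subseteq \pi(\G_Z) \subseteq \CK_\bH.
\end{equation}

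\subsection{}
It remains to compute $\CK_\bH$ and $\CD_\bH$. Let $\mathbf e_i$ be the standard basis of the cocharacter lattice of $\GL_n$ or $\Sp_n$. The indices fall into blocks according to the slopes. Let $\iota(i)$ be the first index in the block of $i$. The map $\vp$ sends $\mathbf e_i$ to $\mathbf e_{i+1}$ inside a block, and sends the last vector of a block to the first one. For the block of slope $1/2$ in $\Sp_n$, it sends the last vector to minus the first one. We have
\[ \theta_i^\vee = \mathbf e_{i+1} - \mathbf e_{\iota(i)}, \quad \text{except that } \theta_d^\vee = -\mathbf e_{\iota(d)} \text{ for } \Sp_n. \]
Moreover, if $i$ lies in the block of slope $\l$, then $n_i \in \BZ$ if and only if $e_\l$ divides $i - \iota(i) + 1$.

The maximal parahoric subgroups of $\GL_{m_\l}(D_\l)$ are the conjugates of $\GL_{m_\l}(\CO_\l)$. On the block $\Sp_{2m}$, the condition $\<y, \theta_i\> \equiv n_i \bmod \BZ$ determines $\Phi_0$. For even $m$ it has type $C_{m/2} \times C_{m/2}$, with the factors swapped by $F$. For odd $m$ it has type $A_{m-1}$, and the centre of $\bar H$ is anisotropic. This identifies $\CK_\bH$ with the groups in the introduction.

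Modulo $p\vp - 1$, each block is cyclic and generated by its first vector $\mathbf e_\iota$, with $\mathbf e_{\iota+t} = p^{-t}\mathbf e_\iota$. Its order is $p^{m_\l e_\l} - 1$, or $p^m + 1$ for the block $\Sp_{2m}$.

Let $\l$ be separated, and let $\pi$ be the projection of $\bM$ onto the block of $\l$ (in the polarized case, that of $1-\l$). All interior indices of this block are free, and so is some $j \in J$ at one of its ends. Hence $\pi$ is admissible. The image of $\theta_j^\vee$ is $\pm\mathbf e_\iota$, so $\CD_\bH = 0$. Now \eqref{between} gives part (1) of both theorems.

In the situation of part (2), all indices are free, and we take $\bH = \bM$. The $\theta_j^\vee$ with $j \in J$ identify the generators of all blocks with one element $\mathbf e$. A block of general linear type then imposes the relation $(p^{e_\l} - 1)\mathbf e = 0$.

For $\GL_n$, the quotient of $\BZ^n$ by these relations is $\BZ/(p^e - 1)$. The exact sequence $0 \to X \to \BZ^n \to \BZ \to 0$ identifies $\CD$ with the kernel of the surjection $\BZ/(p^e - 1) \to \BZ/(p-1)$. So $\CD$ is cyclic of order $(p^e - 1)/(p - 1)$.

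For $\Sp_n$ and even $m$, we have $n_d \in \BZ$, so $\theta_d^\vee$ kills $\mathbf e$ and $\CD = 0$. For odd $m$, the last block imposes $(p^m + 1)\mathbf e = 0$, and also $(p^2 - 1)\mathbf e = 0$ if $m \ge 3$. These relations amount to $(p+1)\mathbf e = 0$. The relation from another block is then automatic if $e_\l$ is even, and becomes $2\mathbf e = 0$ if $e_\l$ is odd.

Together with \eqref{exact} and \eqref{between}, this proves part (2) of Theorems \ref{pdiv} and \ref{pol}. \qed

\begin{thebibliography}{dJO}

\bibitem[AN]{AN} J. Achter and P. Norman, \emph{Local monodromy of $p$-divisible groups}, Trans. Amer. Math. Soc. 362 (2010), 985--1007.

\bibitem[Bh]{Bh} T. Bhatnagar, \emph{Local monodromy of unit root $F$-isocrystals from Shimura varieties}, arXiv:2607.10054.

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, \emph{On the irreducibility of Deligne--Lusztig varieties}, C. R. Math. Acad. Sci. Paris 343 (2006), 37--39.

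\bibitem[C1]{C1} C.-L. Chai, \emph{Local monodromy for deformations of one dimensional formal groups}, J. Reine Angew. Math. 524 (2000), 227--238.

\bibitem[C2]{C2} C.-L. Chai, \emph{Local monodromy of Hilbert modular varieties}, preprint, 2008.

\bibitem[DL]{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

\bibitem[dJO]{dJO} A. J. de Jong and F. Oort, \emph{Purity of the stratification by Newton polygons}, J. Amer. Math. Soc. 13 (2000), 209--241.

\bibitem[G]{G} B. Gross, \emph{Ramification in $p$-adic Lie extensions}, Ast\'erisque 65 (1979), 81--102.

\bibitem[vHX]{vHX} P. van Hoften and L. X. Xiao, \emph{Monodromy and irreducibility of Igusa varieties}, Amer. J. Math.

\bibitem[I]{I} J. Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan 20 (1968), 96--106.

\bibitem[L]{L} E. Lau, \emph{Tate modules of universal $p$-divisible groups}, Compos. Math. 146 (2010), 220--232; arXiv:0803.1390.

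\bibitem[M]{M} W. Malten, \emph{From braids to transverse slices in reductive groups}, preprint, 2021.

\bibitem[MP]{MP} A. Moy and G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994), 393--408.

\bibitem[N]{N} S. Nie, \emph{Steinberg's cross-section of Newton strata}, arXiv preprint, July 2023.

\bibitem[O1]{O1} F. Oort, \emph{Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann. of Math. 152 (2000), 183--206.

\bibitem[O2]{O2} F. Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001, 417--440.

\bibitem[OZ]{OZ} F. Oort and Th. Zink, \emph{Families of $p$-divisible groups with constant Newton polygon}, Doc. Math. 7 (2002), 183--201.

\bibitem[St]{St} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

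\bibitem[Str]{Str} M. Strauch, \emph{Galois actions on torsion points of one-dimensional formal modules}, J. Number Theory 130 (2010), 528--533.

\bibitem[T]{T} Y. Tian, \emph{$p$-adic monodromy of the universal deformation of a HW-cyclic Barsotti--Tate group}, Doc. Math. 14 (2009), 397--440.

\bibitem[Z]{Z} Th. Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002), 127--248.

\end{thebibliography}

\end{document}
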